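\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Zeros and Griffiths singularities for the dilute Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1969 Griffiths discovered that a randomly diluted Ising ferromagnet is singular in the magnetic field below the critical temperature of the undiluted model, even where it is still paramagnetic. We prove that such singularities also occur in the temperature, at zero field.

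On $\Z^d$, $d\ge 2$, for every edge density below the percolation threshold outside a set of Hausdorff dimension zero, the quenched free energy is analytic for $\beta<\beta_c$ and smooth but nowhere analytic on $[\beta_c,\infty)$. On $\Z^2$ we obtain the singularity at $\beta_c$ for almost every density in $(0,1)$. More generally, for almost every subcritical dilution of a lattice model, the singular points are exactly the real limit points of the zeros of its finite clusters.

The proof converts decay of correlations into analyticity in the density, and then uses separate analyticity to exclude cancellation between zeros.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$, let $G$ be a finite set of edges of $\Z^d$ and let $V(G)$ be the set of their endpoints. The \emph{Ising model} on $G$ at inverse temperature $\beta>0$ gives $\sigma\in\{\pm1\}^{V(G)}$ a probability proportional to its term in the \emph{partition function}
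\[
Z_G(\beta):=2^{-|V(G)|}\sum_{\sigma}\exp\Big(\beta\sum_{xy\in G}\sigma_x\sigma_y\Big).
\]
In the \emph{dilute} Ising model the edge set is random. Let $\omega$ contain each edge of $\Z^d$ independently with probability $p$. The \emph{quenched free energy} is
\begin{equation}\label{eq:f}
f(p,\beta):=\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\,\E_p\log Z_{\omega\cap\Lambda}(\beta),
\end{equation}
where the limit runs over boxes and $\omega\cap\Lambda$ consists of the edges of $\omega$ inside $\Lambda$. We write $\beta_c$ for the critical point of the undiluted model and $p_c$ for the percolation threshold.

Dilution moves the onset of long-range order to a value of $\beta$ larger than $\beta_c$, and for $p<p_c$ there is no order at any temperature. Griffiths~\cite{Griffiths} found that analyticity is nevertheless lost at $\beta_c$: for $\beta>\beta_c$ the magnetisation is not analytic in the external field at zero field. See also S\"ut\H{o}~\cite{Suto}. The cause is that $\omega$ contains arbitrarily large regions without missing edges. The range between $\beta_c$ and the onset of order is now called the \emph{Griffiths phase}~\cite{RSP,Bray}. Rigorous work on this regime includes decay of correlations and infinite differentiability~\cite{FI,DKP}, slow relaxation~\cite{CMM} and loss of the Gibbs property~\cite{EMSS}.

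The same picture suggests that $f(p,\cdot)$ is singular in the \emph{temperature}. As far as we know this has not been proved for any $0<p<1$, and there is a specific obstacle. For $p<p_c$ the derivative of the free energy is essentially a series of simple poles, placed at the zeros of the partition functions of the finite clusters. In the field variable the Lee--Yang theorem puts all poles on a line, which prevents them from cancelling. The zeros in $\beta$, known as \emph{Fisher zeros}, obey no such constraint. It has been known since Wolff~\cite{Wolff} that a series of poles with positive residues can continue analytically into a region where the poles accumulate. The closest result we are aware of is due to Giacomin and Greenblatt~\cite{GG}, who obtain a Griffiths singularity for a simplified pinning model from precise asymptotics of its zeros.

Our starting point is recent work of Peters, Regts and Reppekus~\cite{PRR} on the hard-core model. They show that decay of correlations at a real parameter makes a recursion of large fixed depth contracting, and that the contraction survives a complex perturbation. They also show that zeros can approach the real axis when correlations decay only beyond a growing distance. The Griffiths phase behaves in the second way as a function of $\beta$. We exploit that it can still behave in the first way as a function of $p$. This leads to the following result.

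\begin{main}
Let $d\geq 2$. For every $p\in[0,1]$ the function $f(p,\cdot)$ is real analytic on $(0,\beta_c)$. Moreover, there is a set $\mathcal E$ of Hausdorff dimension zero such that the following holds for all $p\in(0,1)\setminus\mathcal E$.
\begin{itemize}
\item[(i)] If $p<p_c$, then $f(p,\cdot)$ is infinitely differentiable on $(0,\infty)$, but it is analytic at no point of $[\beta_c,\infty)$.
\item[(ii)] If $d=2$, then $f(p,\cdot)$ is not analytic at $\beta_c$, also when $p\geq p_c$.
\end{itemize}
\end{main}

In particular, $f$ is not jointly analytic at any point of $(0,p_c]\times[\beta_c,\infty)$, with no exceptions. We do not prove that $\mathcal E$ is empty, and above the percolation threshold we only treat $d=2$ and the point $\beta_c$.

Section~\ref{ssec:defs} states a version for general models. Section~\ref{ssec:hc} applies it to the hard-core model, and Section~\ref{ssec:approach} describes the proof.

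\subsection{Definitions and main result}\label{ssec:defs}
Only a few properties of the partition function are needed.

\begin{defn}\label{def:model}
A \emph{bond model} assigns an entire function $Z_G$ to each finite set $G$ of edges of $\Z^d$, subject to two conditions.
\begin{itemize}
\item[(a)] $Z_G$ is invariant under translations of $G$, and equals the product of $Z_C$ over the connected components $C$ of $G$.
\item[(b)] For each $s_0>0$ there are a disc centred at $s_0$ and a constant $A>1$ such that, for all $G$, we have $|Z_G|\le A^{|G|}$ on the disc and $Z_G\ge A^{-|G|}$ on its real diameter.
\end{itemize}
A \emph{site model} is defined in the same way, with finite sets of vertices. We write $\mathcal Z\subseteq\C$ for the closure of the set of zeros of all the $Z_G$.
\end{defn}

For a site model we dilute vertices instead of edges, $V(G)$ means $G$, and $p_c$ is the threshold for site percolation. For any model and $p<p_c$, formula~\eqref{eq:f} defines a free energy $f(p,s)$; see~\eqref{eq:series} below.

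A Borel set in $\C$ is \emph{polar} if its logarithmic capacity is zero. Countable unions of polar sets are polar, and polar sets have Hausdorff dimension zero. We refer to~\cite{Ransford} for potential theory.

\begin{thm}\label{thm:general}
For every bond or site model there is a polar set $\mathcal E$ such that, for all $p\in(0,p_c)\setminus\mathcal E$ and all $s_0>0$,
\[
f(p,\cdot)\text{ is analytic at }s_0\quad\text{if and only if}\quad s_0\notin\mathcal Z.
\]
\end{thm}

To apply this to the Ising model we locate the positive limit points of its Fisher zeros.

\begin{thm}\label{thm:zeros}
For the Ising model on $\Z^d$, $d\ge2$, we have $\mathcal Z\cap(0,\infty)=[\beta_c,\infty)$.
\end{thm}

The part of these statements that concerns $\beta<\beta_c$ is essentially known. Ott~\cite{Ott} proved analyticity for the undiluted model. Zero-freeness can be derived from the inequality of Ding, Song and Sun~\cite{DSS} along the lines of Dobrushin and Shlosman~\cite{DS}, or of Shao and Shi~\cite{ShaoShi}. We include a short proof. Our contribution concerns $\beta\ge\beta_c$.

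The next result shows that cancellation between zeros really occurs. Thus Theorem~\ref{thm:zeros} alone does not imply a singularity.

\begin{thm}\label{thm:smooth}
Let $0<p<p_c$, and multiply the interaction along each edge of $\omega$ by an independent exponential random variable of mean one. Then every complex neighbourhood of every $\beta_0>0$ contains, with positive probability, a zero of the partition function of the cluster of the origin. Nevertheless the quenched free energy is analytic on $(0,\infty)$.
\end{thm}

\subsection{The dilute hard-core model}\label{ssec:hc}
The independence polynomials $Z_G(\lambda)$ of the finite induced subgraphs of $\Z^d$ form a site model. Let $\lambda_{\rm S}$ be the supremum of all $\lambda$ such that this family has strong spatial mixing throughout $(0,\lambda]$. Define $\lambda_{\rm V}$ in the same way for the very strong spatial mixing of~\cite{PRR}. The hard-core model on $\Z^d$ has a phase transition~\cite{Dobrushin}, so $\lambda_{\rm S}<\infty$.

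\begin{cor}
There is $\lambda_{\rm G}\in[\lambda_{\rm V},\lambda_{\rm S}]$ such that, for all $p\in(0,p_c)$ outside a polar set, the free energy of the site-diluted hard-core model is analytic on $(0,\lambda_{\rm G})$ and not at $\lambda_{\rm G}$.
\end{cor}
\begin{proof}
Let $\lambda_{\rm G}:=\inf(\mathcal Z\cap[0,\infty))$, which is positive by~\cite{ScottSokal}. Very strong spatial mixing at $\lambda$ implies $\lambda\notin\mathcal Z$ by the main theorem of~\cite{PRR}, so $\lambda_{\rm G}\ge\lambda_{\rm V}$. If $[0,\lambda]$ is disjoint from $\mathcal Z$, then strong spatial mixing holds on $(0,\lambda]$ by~\cite{Regts}, so $\lambda_{\rm G}\le\lambda_{\rm S}$. Now apply Theorem~\ref{thm:general}.
\end{proof}

\subsection{Proof approach}\label{ssec:approach}
Expand $f(p,s)=\sum_k a_k(s)p^k$ at $p=0$. Each coefficient involves finitely many clusters, and a given zero cannot cancel in the first coefficient in which it appears. It therefore suffices to show that analyticity of $f(p,\cdot)$ at $s_0$, for a non-polar set of densities, forces all the $a_k$ to be holomorphic on one neighbourhood of $s_0$.

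For this we need $f$ to be holomorphic in $p$ on a strip that joins these densities to $0$. Exponential decay of the Chebyshev coefficients of $f(p,\cdot)$ then propagates along the strip. This step is a quantitative form of the classical separate analyticity argument of Bernstein and Siciak~\cite{Siciak}. Polar exceptional sets arise in the same way in work of Lelong~\cite{Lelong}.

Below $p_c$ the strip comes from the exponential tail of the cluster size, as in Kesten~\cite{Kesten}. Above $p_c$ it has to come from decay of correlations. Here we apply the idea of~\cite{PRR} with $p$ as the complex parameter, taking as our recursion the local sampler of Anand and Jerrum~\cite{AJ}. In the plane, at $\beta_c-\varepsilon$, this gives a strip of width of order $(\log(1/\varepsilon))^{-1/2}$. The width shrinks slowly enough for the argument to reach past $\beta_c$.

Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:cross} develops the separate analyticity argument, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Theorem~\ref{thm:zeros} is proved in Section~\ref{sec:zeros}, using both the induction on ratios and the normal families argument of~\cite{PRR}. Section~\ref{sec:planar} treats the plane and completes the proof of the Main Theorem. Section~\ref{sec:smooth} proves Theorem~\ref{thm:smooth}, and Section~\ref{sec:conclusion} lists open questions.

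\section{Preliminaries on clusters and correlations}\label{sec:prelim}
We write $B(z,r)$ for an open disc in $\C$. Distances in $\Z^d$ are measured in the supremum norm $\|\cdot\|$, and $\Lambda_R(v)$ is the box of radius $R$ around $v$. Given $p_0\in(0,1)$ we put
\[
\Omega_r:=\{z\in\C\mid \operatorname{dist}(z,[0,p_0])<r\}.
\]

\subsection{Complex densities}
For $z\in\C$ let $\kappa(z):=|z|+|1-z|$ and $\pi(z):=|z|/\kappa(z)$. Then $\kappa(z)\ge1$, $\pi(z)\le|z|$, and for integers $i,j\ge0$,
\begin{equation}\label{eq:tilt}
|z^i(1-z)^j|=\kappa(z)^{i+j}\,\pi(z)^i(1-\pi(z))^j.
\end{equation}
If $F$ depends on finitely many coordinates of $\omega$, then $\E_pF$ is a polynomial in $p$. We denote its value at $z$ by $\E_zF$.

\begin{lem}\label{lem:tree}
Suppose that a randomised algorithm adaptively reads coordinates of $\omega\in\{0,1\}^n$, halts almost surely, and returns a number in $[-1,1]$ with conditional mean $F(\omega)$. Let $Q$ be the number of distinct coordinates it reads. Then
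\[
|\E_zF|\le\E_{\pi(z)}\big[\kappa(z)^Q\big]\qquad\text{for all }z\in\C.
\]
\end{lem}
\begin{proof}
Fix the internal randomness, so that the algorithm is a decision tree. A leaf at which $i$ ones and $j$ zeros have been read contributes its output times $z^i(1-z)^j$. Apply~\eqref{eq:tilt}, sum over the leaves, and average over the internal randomness.
\end{proof}

Now fix a model. For a finite connected $C\neq\emptyset$, let $\partial C$ be the set of edges outside $C$ that have an endpoint in $V(C)$. For a site model let it be the set of vertices outside $C$ with a neighbour in $C$. In both cases $|C|+|\partial C|\le(2d+1)|V(C)|$.

Divide $\log Z_C$ equally among the vertices of each cluster $C$. By Definition~\ref{def:model}(b), each vertex receives at most $d\log A$ in absolute value. For $p<p_c$ all clusters are finite, so the limit~\eqref{eq:f} exists and equals
\begin{equation}\label{eq:series}
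f(p,s)=\sum_{C:\,0\in V(C)}p^{|C|}(1-p)^{|\partial C|}\,\frac{\log Z_C(s)}{|V(C)|}.
\end{equation}
We will use repeatedly that for $p<p_c$ the number of vertices in the cluster of the origin has a finite exponential moment~\cite[Theorem 6.75]{Grimmett}. This holds for bond and site percolation, and the moment is increasing in $p$.

\begin{lem}\label{lem:subcritical}
Let $p_0<p_c$. There is $r\in(0,1]$ such that, for every compact $J\subset(0,\infty)$, the series~\eqref{eq:series} converges uniformly on $\Omega_r\times J$ to a bounded function, holomorphic in the first variable.
\end{lem}
\begin{proof}
On $\Omega_r$ we have $\pi(z)\le p_0+r$ and $\kappa(z)\le1+2r$. By~\eqref{eq:tilt}, the terms with $|V(C)|=n$ contribute at most a constant times
\[
(1+2r)^{(2d+1)n}\,\Pr_{p_0+r}[\text{the cluster of $0$ has at least $n$ vertices}].
\]
For small $r$ this decays exponentially in $n$.
\end{proof}

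In particular $f(p,s)=\sum_{k\ge1}a_k(s)p^k$ near $p=0$, where $a_k$ is a finite linear combination of the functions $\log Z_C$. Its derivative
\begin{equation}\label{eq:ak}
a_k'(s)=\sum_{C:\,0\in V(C),\ |C|\le k}\frac{(-1)^{k-|C|}}{|V(C)|}\binom{|\partial C|}{k-|C|}\frac{Z_C'(s)}{Z_C(s)}
\end{equation}
is meromorphic on $\C$.

\begin{lem}\label{lem:pole}
If $Z_G(\zeta)=0$ for some $G$, then $\zeta$ is a pole of $a_k'$ for some $k$.
\end{lem}
\begin{proof}
Some component of $G$ has a zero at $\zeta$. Let $k$ be the least size of a connected $C$ with $Z_C(\zeta)=0$. In~\eqref{eq:ak} the terms with $|C|<k$ are holomorphic at $\zeta$. The terms with $|C|=k$ have nonnegative residues at $\zeta$, and by translation invariance at least one residue is positive.
\end{proof}

\subsection{Correlations in the Ising model}
Let $\mu_G$ and $\av{\cdot}_G$ denote the Ising measure on $G$ and its expectation. Vertices outside $V(G)$ carry independent uniform spins. A \emph{pinning} $\tau$ fixes finitely many spins, and $\mu^\tau_G$ is the corresponding conditional measure. We use the Griffiths and FKG inequalities and the random-cluster representation~\cite{GrimmettRC} without further comment. We also need the following published results.

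\begin{itemize}
\item[(F1)] For $\beta<\beta_c$ there are $C,c>0$ such that $\av{\sigma_u\sigma_v}_G\le Ce^{-c\|u-v\|}$ for all $G,u,v$~\cite{ABF}. For $d=2$, define $\beta^*$ by $e^{-2\beta^*}=\tanh\beta$. The exact correlation length~\cite{MW}, together with~\cite{MMS}, gives
\[
\av{\sigma_u\sigma_v}_G\le e^{-2(\beta^*-\beta)\|u-v\|}\le e^{-2(\beta_c-\beta)\|u-v\|}.
\]
\item[(F2)] In the presence of arbitrary external fields and pinnings, the covariance of $\sigma_u$ and $\sigma_v$ is at most the zero-field correlation $\av{\sigma_u\sigma_v}_G$~\cite[Corollary 1.3]{DSS}.
\item[(F3)] If $\|v-w\|>R$, then by the Simon--Lieb inequality~\cite{Simon,Lieb},
\[
\av{\sigma_w\sigma_v}_G\le\sum_{u:\,\|u-w\|=R}\av{\sigma_w\sigma_u}_{G\cap\Lambda_R(w)}.
\]
\item[(F4)] For $d\ge3$ and $\beta>\beta_c$ there are $\ell$ and $c>0$ such that, for all large $n$, any two spins in the slab $[0,\ell]\times[-n,n]^{d-1}$ with free boundary have correlation at least $c$. This is Bodineau's theorem~\cite{Bodineau}; see also~\cite[Section 5.7]{GrimmettRC}.
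\end{itemize}

\begin{lem}\label{lem:influence}
Let $\tau$ be a pinning, let $v$ be an unpinned vertex and let $S$ be a finite set of other unpinned vertices. For all $\eta,\eta'\in\{\pm1\}^S$,
\[
\big|\mu_G^{\tau,\eta}(\sigma_v=1)-\mu_G^{\tau,\eta'}(\sigma_v=1)\big|\le(1+e^{4d\beta})^2\sum_{w\in S}\av{\sigma_v\sigma_w}_G.
\]
\end{lem}
\begin{proof}
Change the spins of $S$ one at a time. Let $\nu$ be the measure in which the spin $w$ that is being changed is left free. The resulting change in probability is, up to sign,
\[
\frac{\operatorname{Cov}_\nu(\sigma_v,\sigma_w)}{4\,\nu(\sigma_w=1)\,\nu(\sigma_w=-1)}.
\]
The numerator lies in $[0,\av{\sigma_v\sigma_w}_G]$ by (F2). Both probabilities in the denominator are at least $(1+e^{4d\beta})^{-1}$.
\end{proof}

The next lemma is a standard concavity argument, cf.\ Harris~\cite{Harris}. It shows in particular that $\beta_c$ lies strictly inside the paramagnetic phase whenever $p<1$.

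\begin{lem}\label{lem:annealed}
If $\tanh\beta'=p\tanh\beta$, then $\E_p\av{\sigma_u\sigma_v}_{\omega\cap G,\beta}\le\av{\sigma_u\sigma_v}_{G,\beta'}$.
\end{lem}
\begin{proof}
Give each edge $e=xy$ its own parameter $t_e=\tanh\beta_e\geq0$. As a function of $t_e$, the correlation is the M\"obius transformation $(A+Bt_e)/(1+Ct_e)$. Here $A$, $B$ and $C$ are the expectations of $\sigma_u\sigma_v$, $\sigma_u\sigma_v\sigma_x\sigma_y$ and $\sigma_x\sigma_y$ at $t_e=0$. Since $C\ge0$ and $B\ge AC$, this function is concave. Apply Jensen's inequality to one edge at a time.
\end{proof}

\section{Separate analyticity in a thin strip}\label{sec:cross}
We first estimate how smallness on a non-polar set spreads along a strip.

\begin{lem}\label{lem:spread}
Let $E\subseteq[0,p_0]$ be compact and non-polar. There is $c_E>0$ such that the following holds for all $r\in(0,1]$ and $\gamma\in(0,1)$. If $g$ is holomorphic on $\Omega_r$, with $|g|\le1$ on $\Omega_r$ and $|g|\le\gamma$ on $E$, then
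\[
|g|\le\gamma^{\theta}\quad\text{on }B(0,r/4),\qquad\text{where }\theta:=c_E\,9^{-4/r}.
\]
\end{lem}
\begin{proof}
By Frostman's theorem the equilibrium measure $\nu$ of $E$ satisfies
\[
0<S:=\sup_{z\in\C}\int\log\frac{2}{|z-w|}\,d\nu(w)<\infty.
\]
Let $\Gamma(z,w)$ be the Green function of $\Omega_r$, and put $h(z):=S^{-1}\int\Gamma(z,w)\,d\nu(w)$. For $w\in E$ we have $B(w,r)\subseteq\Omega_r\subseteq B(w,2)$, and hence
\[
\log\frac r{|z-w|}\le\Gamma(z,w)\le\log\frac2{|z-w|}.
\]
Thus $0\le h\le1$. Moreover $h$ is harmonic off $E$ and tends to $0$ at $\partial\Omega_r$. The function $\log|g|+h\log(1/\gamma)$ is therefore subharmonic on $\Omega_r\setminus E$, with nonpositive upper limits at $E$ and at $\partial\Omega_r$. The maximum principle gives $|g|\le\gamma^h$ on $\Omega_r$.

It remains to bound $h$ from below. Fix $w\in E$, and suppose that $\Gamma(\cdot,w)\ge m$ on $B(x,r/4)$ for some $x\in[0,p_0]$. Let $x'\in[0,p_0]$ with $|x-x'|\le r/4$, and let $z\in B(x',r/4)$. Then
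\[
B(x,r/4)\subseteq B(z,3r/4)\subseteq\Omega_r.
\]
Since $\Gamma(\cdot,w)$ is nonnegative and superharmonic, the mean value inequality yields $\Gamma(z,w)\ge m/9$. Starting from $x=w$ and $m=\log2$, we reach $x=0$ in at most $4/r+1$ steps. So we may take $c_E=\log2/(9S)$.
\end{proof}

For a compact interval $J$ and $\rho>1$, let $\mathcal B_\rho(J)$ be the open ellipse with foci at the endpoints of $J$ and semi-major axis $|J|(\rho+\rho^{-1})/4$. We recall Bernstein's theorem~\cite[Chapter 8]{Trefethen}. If $g$ is holomorphic on $\mathcal B_\rho(J)$ and bounded by $M$, then its $n$-th Chebyshev coefficient on $J$ is at most $2M\rho^{-n}$ in modulus. Conversely, a continuous function on $J$ with Chebyshev coefficients $O(\rho^{-n})$ extends holomorphically to $\mathcal B_\rho(J)$.

The following proposition is the source of all the singularities in this paper.

\begin{prop}\label{prop:cross}
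Consider a model, a point $s_0\in\mathcal Z\cap(0,\infty)$, and numbers $p_0\in(0,1)$ and $\delta\in(0,s_0)$. Assume that $f(p,s)$ exists on $[0,p_0]\times[s_0-\delta,s_0)$ and is continuous in $s$. Assume also that for each small $\varepsilon>0$ it extends to a bounded function on
\[
\Omega_{r(\varepsilon)}\times[s_0-\delta,s_0-\varepsilon]
\]
that is holomorphic in the first variable, where $r(\varepsilon)\in(0,1]$ and
\begin{equation}\label{eq:width}
r(\varepsilon)\log(1/\varepsilon)\to\infty\qquad\text{as }\varepsilon\to0.
\end{equation}
Then the set of $p\in[0,p_0]$ for which $f(p,\cdot)$ is analytic at $s_0$ is contained in a polar set.
\end{prop}
\begin{proof}
For an integer $m>1/\delta$, let $E_m$ be the set of $p\in[0,p_0]$ such that the restriction of $f(p,\cdot)$ to $(s_0-1/m,s_0)$ has a holomorphic extension to $B(s_0,1/m)$ bounded by $m$. By Montel's theorem and continuity in $p$, each $E_m$ is compact. These sets cover the set in the statement. So we suppose that $E=E_m$ is non-polar and derive a contradiction.

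Let $\varepsilon<1/(4m)$ be small, and put $r:=r(\varepsilon)$ and $J:=[s_0-1/(2m),s_0-\varepsilon]$. Then $|J|\ge1/(4m)$ and $\mathcal B_2(J)\subseteq B(s_0,1/m)$. Let $M\ge m$ bound $|f|$ on $\Omega_r\times J$. By Vitali's theorem, $f(z,\cdot)$ is continuous on $J$ for each $z\in\Omega_r$. Its Chebyshev coefficients $c_n(z)$ are holomorphic in $z$ and satisfy
\[
|c_n|\le2M\ \text{ on }\Omega_r,\qquad|c_n|\le2M\,2^{-n}\ \text{ on }E.
\]
Lemma~\ref{lem:spread} gives $|c_n|\le2M\,2^{-\theta n}$ on $B(0,r/4)$, with $\theta=c_E9^{-4/r}$.

The $n$-th Chebyshev coefficient of $a_k$ is the $k$-th Taylor coefficient of $c_n$ at $0$. By Cauchy's estimate it is at most $2M(4/r)^k2^{-\theta n}$ in modulus. Hence every $a_k$ extends holomorphically to the ellipse $\mathcal B_{2^\theta}(J)$, which does not depend on $k$.

This ellipse passes the right endpoint of $J$ by
\[
\frac{|J|}2\big(\cosh(\theta\log2)-1\big)\ge\frac{(\theta\log2)^2}{16m}.
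\]
By~\eqref{eq:width} we have $\theta\geq\varepsilon^{o(1)}$, so for small $\varepsilon$ this distance exceeds $\varepsilon$. The ellipse is then a neighbourhood of $s_0$ in which no $a_k'$ has a pole. By Lemma~\ref{lem:pole} it contains no zero of any $Z_G$, contradicting $s_0\in\mathcal Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}
One direction is the classical argument of Yang and Lee~\cite{YangLee}, and needs no exceptional set.

\begin{lem}\label{lem:YL}
Let $s_0\in(0,\infty)\setminus\mathcal Z$ and $p\in[0,1]$. If the limit~\eqref{eq:f} exists for real $s$ near $s_0$, then it is analytic at $s_0$.
\end{lem}
\begin{proof}
Take a disc $B(s_0,\delta)$ as in Definition~\ref{def:model}(b) that avoids $\mathcal Z$. On it each $Z_G$ has a holomorphic logarithm, with $\operatorname{Re}\log Z_G\le|G|\log A$ and $|\log Z_G(s_0)|\le|G|\log A$. The Borel--Carath\'eodory inequality gives $|\log Z_G|\le5|G|\log A$ on $B(s_0,\delta/2)$. So the functions in~\eqref{eq:f} are uniformly bounded there, and Vitali's theorem applies.
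\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $D$ be a countable dense subset of $\mathcal Z\cap(0,\infty)$. For each $s_0\in D$ and each rational $p_0<p_c$, Lemma~\ref{lem:subcritical} verifies the hypotheses of Proposition~\ref{prop:cross} with $r(\varepsilon)$ constant. Let $\mathcal E$ be the union of the resulting polar sets.

If $p\in(0,p_c)\setminus\mathcal E$, then $f(p,\cdot)$ is not analytic at any point of $D$. The points of analyticity form an open set, so the same holds on all of $\mathcal Z\cap(0,\infty)$. Lemma~\ref{lem:YL} gives the converse.
\end{proof}

\section{The positive limit points of the Fisher zeros}\label{sec:zeros}
We now turn to the Ising model. Since $\mathcal Z$ is closed, Theorem~\ref{thm:zeros} follows from Propositions~\ref{prop:free} and~\ref{prop:accumulate} below.

\subsection{Decay of correlations excludes zeros}
As in~\cite{PRR}, we show by induction that complex ratios stay close to their real values.

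\begin{prop}\label{prop:free}
If $0<\beta_0<\beta_c$, then $\beta_0\notin\mathcal Z$.
\end{prop}
\begin{proof}
Let $n_L$ be the number of points at distance $L$ from the origin. We will choose first $L$ and then $\delta$, both independently of $G$, and we set $\alpha:=1/(2n_L)$.

For a pinning $\tau$ of part of $V(G)$, let $Z^\tau(\beta)$ be the sum defining $Z_G(\beta)$, restricted to configurations that agree with $\tau$. When it is nonzero, define the complex measure $\mu^\tau_\beta$ by the usual formula. We claim that for $|\beta-\beta_0|<\delta$ we have $Z^\tau(\beta)\ne0$, and
\begin{equation}\label{eq:IH}
\left|\frac{\mu_\beta^\tau(\sigma_v=\pm1)}{\mu_{\beta_0}^\tau(\sigma_v=\pm1)}-1\right|\le\alpha\qquad\text{for every unpinned }v.
\end{equation}
We use induction on the number of unpinned vertices. If there are none, the claim is clear.

Let $v$ be unpinned, and let $\tau^\pm$ extend $\tau$ by $\sigma_v=\pm1$. Let $S$ be the set of unpinned vertices at distance $L$ from $v$. By induction the ratios
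\[
R:=\frac{Z^{\tau^+}}{Z^{\tau^-}}\qquad\text{and}\qquad R_\eta:=\frac{Z^{\tau^+,\eta}}{Z^{\tau^-,\eta}},\quad\eta\in\{\pm1\}^S,
\]
are well defined, and $R(\beta)=\sum_\eta\mu_\beta^{\tau^-}(\eta)R_\eta(\beta)$. The contribution of the edges outside $\Lambda_L(v)$ cancels in $R_\eta$. So only finitely many different functions $R_\eta$ occur for a given $L$, and each is continuous at $\beta_0$.

Pinning the vertices of $S$ one at a time and using~\eqref{eq:IH}, we obtain
\[
\big|\mu_\beta^{\tau^-}(\eta)/\mu_{\beta_0}^{\tau^-}(\eta)-1\big|\le(1+\alpha)^{n_L}-1\le2n_L\alpha=1.
\]
Both measures have total mass one. Therefore
\[
|R(\beta)-R(\beta_0)|\le2n_L\alpha\max_{\eta,\eta'}|R_\eta(\beta_0)-R_{\eta'}(\beta_0)|+2\max_\eta|R_\eta(\beta)-R_\eta(\beta_0)|.
\]
At $\beta_0$ all these ratios lie in $[e^{-4d\beta_0},e^{4d\beta_0}]$. By Lemma~\ref{lem:influence} and (F1), the first maximum is thus $O(n_Le^{-cL})$. Choose $L$ so that the first term is at most $\alpha e^{-4d\beta_0}/8$, and then $\delta$ so that the second is too.

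Now $R(\beta)=R(\beta_0)(1+\zeta)$ and $1+R(\beta)=(1+R(\beta_0))(1+\zeta')$ with $|\zeta|,|\zeta'|\le\alpha/4$. It follows that $Z^\tau=Z^{\tau^-}(1+R)\ne0$. The two quotients in~\eqref{eq:IH} are $(1+\zeta)/(1+\zeta')$ and $1/(1+\zeta')$, and both are within $\alpha$ of $1$.
\end{proof}

\subsection{Long-range order produces zeros}
We will use large cubes as nearly rigid spins.

\begin{lem}\label{lem:cube}
Let $\beta>\beta_c$. There is $c>0$ such that, for all large even $N$, any two spins on a common one-dimensional edge of the cube $[0,N]^d$ with free boundary have correlation at least $c$.
\end{lem}
\begin{proof}
For $d\ge3$ the two spins lie in a copy of the slab in (F4), with $n=N/2$, placed along a face of the cube.

Let $d=2$, and let $u,v$ lie on one side of the square. Consider the Ising model on the $N^2$ faces at the dual parameter $\beta^*<\beta_c$. Let each boundary edge between $u$ and $v$ exert a field $s\beta^*$ on its adjacent face, and let each other boundary edge exert a field $s'\beta^*$. Write $F(s,s')$ for the logarithm of the partition function. By Kramers--Wannier duality,
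\[
\av{\sigma_u\sigma_v}=\exp\big(F(-1,1)-F(1,1)\big).
\]
Since $F(s,s')=F(-s,-s')$, we have
\[
2\big(F(1,1)-F(-1,1)\big)=\int_{-1}^1\int_{-1}^1\partial_s\partial_{s'}F\,ds\,ds'.
\]
The integrand is $(\beta^*)^2$ times a sum of covariances, one for each pair consisting of a boundary edge between $u$ and $v$ and a boundary edge elsewhere. By (F2) and (F1), each covariance is exponentially small in the distance between the two edges. The sum over all such pairs is therefore bounded independently of $N$, $u$ and $v$.
\end{proof}

\begin{prop}\label{prop:accumulate}
If $\beta_0>\beta_c$, then $\beta_0\in\mathcal Z$.
\end{prop}
\begin{proof}
Write $t=\tanh\beta$ and $t_0=\tanh\beta_0$. Suppose that a disc $U$ centred at $\beta_0$ avoids $\mathcal Z$. After shrinking it, we may assume that $0<|t|<1$ on $U$ and that the real points of $U$ exceed $\beta_c$.

For $L\ge3$ let $M:=\lceil t_0^{-L}\rceil$ and $N:=2ML$. We denote points of the first coordinate plane by pairs. Let $G_L$ consist of all edges of the cubes
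\[
K^-:=[-N,0]\times[0,N]^{d-1}\qquad\text{and}\qquad K^+:=[2,N+2]\times[0,N]^{d-1},
\]
together with $M$ disjoint paths of length $L$, which we call bridges. For $0\le i<M$, the $i$-th bridge follows straight segments through
\[
(0,iL+1),\quad(1,iL+1),\quad(1,iL+L-1),\quad(2,iL+L-1).
\]
Put $x=(0,0)$ and $y=(2,0)$. Then $\rho_L(\beta):=\av{\sigma_x\sigma_y}_{G_L}$ is holomorphic on $U$.

We first show that $(\rho_L)_L$ is a normal family. The vertices $x$ and $y$ are joined by a path $P_2$ of length two through $(1,0)$, and by a path $P_4$ of length four through $(0,-1)$, $(1,-1)$ and $(2,-1)$. Neither path has an inner vertex in $V(G_L)$. Summing over the inner spins gives
\[
Z_{G_L\cup P_k}=Z_{G_L}\,(\cosh\beta)^k\,(1+t^k\rho_L),\qquad k=2,4.
\]
So $\rho_L$ never equals $-t^{-2}$ or $-t^{-4}$ on $U$. The functions $(\rho_L+t^{-2})/(t^{-2}-t^{-4})$ thus omit $0$, $1$ and $\infty$, and Montel's theorem applies. As $|\rho_L(\beta_0)|\le1$, a subsequence of $(\rho_L)_L$ converges to a holomorphic function $\rho\colon U\to\C$.

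Now let $\beta\in U$ be real. Suppose first that $\beta<\beta_0$, so that $Mt^L\to0$. Raising the couplings inside the cubes to infinity shows that
\[
0\le\rho_L(\beta)\le\tanh\big(M\operatorname{artanh}t^L\big)\to0.
\]

Suppose next that $\beta>\beta_0$, so that $Mt^L\to\infty$. In the random-cluster representation, each edge is open with conditional probability at least $t$. Given the bridges, the law in the cubes dominates the product of their free measures. We may therefore bound $\rho_L$ from below by the probability that $x$ and $y$ are connected when the cubes are independent and free, and each bridge is independently open with probability $t^L$.

Call a bridge useful if its endpoints are connected to $x$ within $K^-$ and to $y$ within $K^+$. By Lemma~\ref{lem:cube}, the expected number of useful bridges is at least $c^2M$. Hence with probability at least $c^2/2$ there are at least $c^2M/2$ of them, and
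\[
\rho_L(\beta)\ge\frac{c^2}2\Big(1-(1-t^L)^{c^2M/2}\Big)\to\frac{c^2}2.
\]
So $\rho$ vanishes to the left of $\beta_0$ and is positive to its right. This contradicts the identity theorem.
\end{proof}

\section{Beyond the percolation threshold in the plane}\label{sec:planar}
In this section $d=2$. We prove the following proposition, and then the Main Theorem.

\begin{prop}\label{prop:strip}
Let $p_0\in(1/2,1)$. There is $c>0$ such that for all small $\varepsilon>0$, with $r=c(\log(1/\varepsilon))^{-1/2}$, the function $f$ extends to a bounded function on $\Omega_r\times(0,\beta_c-\varepsilon]$ that is holomorphic in the first variable.
\end{prop}

\subsection{A recursion of logarithmic depth}
Fix $p_1\in(p_0,1)$. Throughout, $p\le p_1$ and $\beta\le\beta_c-\varepsilon$. We also fix a finite box $\Lambda$ and remove from $\omega$ all edges outside it. No constant will depend on $p$, $\beta$ or $\Lambda$.

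By Lemma~\ref{lem:annealed} and (F1), there is $a=a(p_1)\in(0,1]$ such that
\begin{equation}\label{eq:annealed}
\E_p\av{\sigma_u\sigma_v}_{\omega}\le e^{-a\|u-v\|}.
\end{equation}
Note that $a$ does not depend on $\varepsilon$. Set
\[
R:=\Big\lceil\frac{24}a\log\frac1\varepsilon\Big\rceil,\qquad q:=e^{-aR/4}\le\varepsilon^6,\qquad L:=\lceil R/\varepsilon\rceil,\qquad N:=(2L+3)^2.
\]
Call a vertex $w$ \emph{bad} if
\[
\sum_{u:\,\|u-w\|=R}\av{\sigma_w\sigma_u}_{\omega\cap\Lambda_R(w)}>q^2.
\]
This event depends only on the edges in $\Lambda_R(w)$. By~\eqref{eq:annealed} and Markov's inequality, its probability is at most $8Rq^2$.

For a vertex $v$, construct a set $W(v)$ as follows. Start with $\Lambda_R(v)$, and keep adding bad vertices of $\Lambda_L(v)$ that are adjacent in $\Z^2$ to the current set. Let $S(v)$ be the outer vertex boundary of $W(v)$ in $\Z^2$, so that $|S(v)|\le N$.

Each $w\in S(v)$ satisfies $\av{\sigma_v\sigma_w}_\omega\le q^2$. Indeed, if $w$ is not bad this follows from (F3). Otherwise $\|w-v\|>L$, and (F1) gives the bound $e^{-2\varepsilon L}\le q^2$. So by Lemma~\ref{lem:influence}, under any pinning, the spins on $S(v)$ change the law of $\sigma_v$ by at most
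\[
\varphi:=(1+e^{8\beta_c})^2Nq^2.
\]
Since $N^2q\to0$ and $R^3q\to0$ as $\varepsilon\to0$, we may assume that
\begin{equation}\label{eq:small}
e(N+2)\varphi\le q,\qquad(7R)^2\cdot8Rq^2\le q,\qquad q^{1/400}\le\frac1{16e}.
\end{equation}

The following procedure is the sampler of Anand and Jerrum~\cite{AJ}, with balls replaced by the sets $W(v)$. Its input is a pinning $\tau$ and an unpinned vertex $v$.

\begin{itemize}
\item[(1)] Find $W(v)$, and let $S$ be the unpinned part of $S(v)$. For $s=\pm1$ compute
\[
m(s):=\min_{\eta\in\{\pm1\}^S}\mu_\omega^{\tau,\eta}(\sigma_v=s).
\]
\item[(2)] Return $s$ with probability $m(s)$. With the remaining probability $m_0\le\varphi$ the call \emph{fails}, and we go to step (3).
\item[(3)] Sample the spins of $S$ one after another by recursive calls, each conditioned on $\tau$ and on the preceding spins of $S$. Call the result $\eta$. Return $s$ with probability $(\mu_\omega^{\tau,\eta}(\sigma_v=s)-m(s))/m_0$.
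\end{itemize}

Apart from its recursive calls, a call at $v$ only reads edges in the boxes $\Lambda_R(w)$ with $w\in W(v)\cup S(v)$.

The expected number of calls at recursion depth $h$ is at most $(N\varphi)^h\le q^h$, so the procedure halts almost surely. Suppose that the calls at depth $h$ are replaced by exact samples. Then by induction the output has law $\mu^\tau_\omega(\sigma_v=\cdot)$. Letting $h\to\infty$ shows that the unmodified procedure has this output law too.

Given an edge $xy$, we sample $\sigma_x$, and then $\sigma_y$ conditioned on $\sigma_x$. Let $Q$ be the total number of distinct edges read.

\begin{lem}\label{lem:moment}
There are $c_1=c_1(p_1)>0$ and $C_\varepsilon<\infty$ such that $\E_p\exp(c_1Q/R)\le C_\varepsilon$.
\end{lem}
\begin{proof}
Let $X$ be the number of failed calls. The first $j$ failures occur among the first $2+jN$ calls, and given the past each call fails with probability at most $\varphi$. By~\eqref{eq:small}, for $j\geq1$,
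\begin{equation}\label{eq:fail}
\Pr[X\ge j]\le\binom{2+jN}j\varphi^j\le q^j.
\end{equation}

Tile $\Z^2$ by squares of $R\times R$ vertices. Call a square \emph{marked} if there is a bad vertex within distance $3R$ of it. By~\eqref{eq:small} this has probability at most $q$. It depends only on the edges within distance $4R$ of the square. Hence squares whose indices agree modulo $10$ in both coordinates are marked independently.

Let $\mathcal W$ be the union of $W(v)\cup S(v)$ over all calls, and let $\mathcal A$ be the set of squares that meet $\mathcal W$. Then $\mathcal A$ is connected and contains the square of $x$, and $Q\le18R^2|\mathcal A|$.

Every vertex of $W(v)\cup S(v)$ is within distance $R+1$ of $v$ or within distance $1$ of a bad vertex. Except for the two initial calls, $v$ itself belongs to $S(v')$ for a failed call at $v'$. So every vertex of $\mathcal W$ is within distance $3R$ of a bad vertex, of $x$ or $y$, or of the vertex of a failed call. At most $49$ squares are within distance $3R$ of a given vertex. Consequently
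\[
|\mathcal A|\le49(X+2)+\#\{\text{marked squares in }\mathcal A\}.
\]

Suppose that $|\mathcal A|=n\ge400$. Then either $X\ge n/200$, or at least $n/2$ squares of $\mathcal A$ are marked. In the second case at least $n/200$ marked squares lie in one of the $100$ residue classes. There are at most $(4e)^n$ connected sets of $n$ squares containing a given square, and each has $2^n$ subsets. By~\eqref{eq:fail} and~\eqref{eq:small},
\[
\Pr[|\mathcal A|=n]\le\big(1+(8e)^n\big)q^{n/200}\le q^{n/400}.
\]
Take $c_1:=a/57600$. Then $\exp(c_1Q/R)\le q^{-|\mathcal A|/800}$, and the lemma follows.
\end{proof}

\subsection{Complex perturbation of the density}
\begin{proof}[Proof of Proposition~\ref{prop:strip}]
For an edge $xy$ in $\Lambda$ let $F(\omega):=\mathbf 1[xy\in\omega]\av{\sigma_x\sigma_y}_\omega$. We claim that $|\E_zF|$ is bounded on $\Omega_r$, uniformly in $\Lambda$, $xy$ and $\beta\le\beta_c-\varepsilon$.

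Suppose first that $z$ is within distance $r$ of $[0,1/4]$. We can compute $F$ by exploring the cluster of $x$, which reads at most four edges per vertex of the cluster. For small $r$ we have $\pi(z)\le3/10<p_c$ and $\kappa(z)\le1+2r$. The claim follows from Lemma~\ref{lem:tree} and the exponential moment of the cluster size.

Suppose next that $z=u+iw$ is within distance $r$ of $[1/4,p_0]$. For small $r$ we have $\pi(z)\le p_1$ and $u\in[1/5,p_1]$. Moreover $\kappa(z)-1$ is only quadratic in the distance to the real axis:
\[
\kappa(z)\le1+\frac{w^2}{2u}+\frac{w^2}{2(1-u)}\le\exp(C_1r^2),
\]
where $C_1=C_1(p_1)$. Choose $c=c(p_1)$ so that $C_1r^2\le c_1/R$ for all small $\varepsilon$. The claim now follows from Lemmas~\ref{lem:tree} and~\ref{lem:moment}, applied to the algorithm that returns $\mathbf 1[xy\in\omega]\sigma_x\sigma_y$.

Finally, $\log Z_\omega(0)=0$ and $\partial_\beta\log Z_\omega=\sum_{xy\in\omega}\av{\sigma_x\sigma_y}_\omega$. Integrating in $\beta$ shows that the polynomials $z\mapsto|\Lambda|^{-1}\E_z\log Z_{\omega}(\beta)$ are uniformly bounded on $\Omega_r$. They converge on $[0,p_0]$, so Vitali's theorem completes the proof.
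\end{proof}

\begin{proof}[Proof of the Main Theorem]
Analyticity on $(0,\beta_c)$ follows from Proposition~\ref{prop:free} and Lemma~\ref{lem:YL}.

Let $p<p_c$. The $k$-th derivative of $\log Z_C$ is a $k$-th cumulant of a random variable bounded by $|C|$, so it is $O_k(|C|^k)$. The series~\eqref{eq:series} can therefore be differentiated termwise any number of times. The rest of (i) follows from Theorems~\ref{thm:general} and~\ref{thm:zeros}.

For (ii), note that $\beta_c\in\mathcal Z$ by Theorem~\ref{thm:zeros}, and that $f(p,\cdot)$ is Lipschitz. The width in Proposition~\ref{prop:strip} satisfies~\eqref{eq:width}. So Proposition~\ref{prop:cross} applies with $s_0=\beta_c$ and any rational $p_0\in(1/2,1)$. The union of all the exceptional sets is polar, and hence has Hausdorff dimension zero.
\end{proof}

\section{Smooth disorder allows zeros to cancel}\label{sec:smooth}
\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
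Given $\beta_0$, choose $J_0$ with $J_0\beta_0>\beta_c$. By Theorem~\ref{thm:zeros}, any neighbourhood of $\beta_0$ contains a zero of $\beta\mapsto Z_C(J_0\beta)$ for some connected $C$ with $0\in V(C)$. By Rouch\'e's theorem it still contains a zero when all couplings on $C$ are close enough to $J_0$. With positive probability the cluster of the origin is $C$ and has such couplings.

For the second statement, let $\Phi_C(K)$ be the logarithm of the partition function of $C$ with interaction strengths $K=(K_e)_{e\in C}$. Then $|\Phi_C(K)|\le\sum_eK_e$. The free energy is given by~\eqref{eq:series}, with $\log Z_C$ replaced by
\[
\psi_C(\beta):=\int_{[0,\infty)^C}\Phi_C(K)\prod_{e\in C}\beta^{-1}e^{-K_e/\beta}\,dK_e.
\]
This function is holomorphic for $\operatorname{Re}\beta>0$, and
\[
|\psi_C(\beta)|\le|C|\,|\beta|\,(\cos\arg\beta)^{-|C|-1}.
\]
Since the cluster size has an exponential moment, the series converges locally uniformly in a sector around the positive real axis.
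\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We expect that the set $\mathcal E$ in the Main Theorem can be taken to be empty. Our argument compares different densities, so it does not certify any single one. Theorem~\ref{thm:smooth} suggests that a proof for all $p$ has to use the discreteness of the disorder.

Above the percolation threshold two questions remain. The first is whether $\beta_c$ is singular for $d\ge3$. In Lemma~\ref{lem:moment}, reading the $R^d$ edges of a block is paid for by a probability $e^{-cR}$. This can only give a strip of width of order $R^{-(d-1)/2}$, which is too narrow for~\eqref{eq:width} when $d\ge3$. The second is whether, for $p>p_c$, every point of the Griffiths phase is singular. By Proposition~\ref{prop:cross} it would suffice to prove analyticity in $p$ in that phase, locally uniformly in $\beta$. We do not know whether this holds.

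\end{document}
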